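\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist{itemsep=2pt,topsep=4pt}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sw}{\mathsf w}
\newcommand{\ext}{\partial^{\mathrm{ext}}}
\newcommand{\eps}{\varepsilon}
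\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

\title{Ornstein--Zernike asymptotics in the whole ordered phase\\ of the Ising model on $\Z^d$ with $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the truncated two-point function of the nearest-neighbour Ising model on $\Z^d$, $d\ge3$, has Ornstein--Zernike asymptotics at every temperature below the critical one. We obtain a mass gap and an expansion to all orders, whose rate and coefficients are analytic in the direction. The same conclusions hold for finite connections in supercritical FK percolation: unconditionally for $q=1,2$, and under two standard hypotheses for other $q\ge1$. This extends to dependent models the recent theorems of Aoun--Khettabi and Fribergh--Hammond on Bernoulli percolation. The proof combines a coarse-graining based on an \emph{a priori} surface bound with a mixing estimate along a chain of cones.
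\end{abstract}

\section{Introduction}
\subsection{Context}
Ornstein and Zernike~\cite{OZ14} predicted that off-critical correlations decay exponentially with a prefactor of order $\norm{x}^{-(d-1)/2}$. In disordered phases, these Ornstein--Zernike (OZ) asymptotics are known non-perturbatively for Bernoulli percolation~\cite{CI02}, the Ising model~\cite{CIV03} and FK percolation~\cite{CIV08}. Ott~\cite{Ott20} proved them for the Ising model in a non-zero field, using random currents.

Ordered phases are less well understood. In the plane the prefactor is different~\cite{CIL10}. For $d\ge3$, the OZ asymptotics were obtained by Bricmont and Fr\"ohlich~\cite{BF85} for the Ising model at very low temperature, and by Campanino and Gianfelice~\cite{CG15} for finite connections in FK percolation with $p$ close to $1$.

The whole supercritical phase has recently been treated for Bernoulli percolation. Building on~\cite{FH24}, Aoun and Khettabi~\cite{AK26} proved the OZ asymptotics for finite connections, with a continuous prefactor. Fribergh and Hammond~\cite{FH26} then established the mass gap, and with it the analyticity of the prefactor and the analyticity and strict convexity of the equidecay surface. FK percolation and low-temperature Ising covariances are listed as open directions in~\cite{AK26}. For the Ising model in the full range $\beta>\beta_c$, the best result we know of is exponential decay, due to Duminil-Copin, Goswami and Raoufi~\cite{DGR20}; see also~\cite{GPPS26}. Here we prove the OZ asymptotics in this range. Together with~\cite{CIV03,Ott20}, this covers every non-critical point of the Ising phase diagram for $d\ge3$.

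\subsection{Basic definitions and properties}
Throughout, $d\ge3$. We write $\norm{\cdot}$ for the Euclidean norm and $|\cdot|$ for the supremum norm. Distances and diameters refer to the latter unless stated otherwise. Let $\Lambda_n(z)=\{y\in\Z^d:|y-z|\le n\}$, with boundary $\partial\Lambda_n(z)=\{y:|y-z|=n\}$ and edge set $E_n(z)$. We omit $z$ when $z=0$.

Let $p\in(0,1)$ and $q\ge1$. The FK measure $\phi^\zeta_n$ gives to $\omega\in\{0,1\}^{E_n}$ a probability proportional to $(p/(1-p))^{|\omega|}q^{k_\zeta(\omega)}$. Here $|\omega|$ counts the open edges, and $k_\zeta(\omega)$ counts the clusters after wiring $\partial\Lambda_n$ according to the partition $\zeta$. The free and wired conditions are denoted by $0$ and $1$. We put $\phi=\lim_n\phi_n^1$ and write $C_0$ for the cluster of $0$. Consider the following properties.
\begin{itemize}[leftmargin=12mm]
\item[(H1)] \emph{Weak mixing:} $\phi^1_n(\omega_e)-\phi^0_n(\omega_e)\le Ce^{-cn}$ for the edges $e$ containing $0$.
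\item[(H2)] \emph{Local uniqueness:} with $\phi$-probability at least $1-Ce^{-cn}$, the restriction of $\omega$ to $E_n$ has a cluster that touches all faces of $\Lambda_n$ and contains every open path in $\Lambda_n$ of diameter at least $n$.
\end{itemize}
Both hold for all $p\in(p_c,1)$ when $q\in\{1,2\}$. Property (H2) is Pisztora's estimate~\cite[Theorem~3.1]{Pis96}, combined with~\cite{GM90} for $q=1$ and with~\cite{Bod05} for $q=2$; see~\cite[Section~3.1]{DGR20}. Property (H1) is trivial for $q=1$. For $q=2$, \cite[Corollary~1.4]{DGR20} gives $|\phi(A\mid B)-\phi(A)|\le e^{-cn}\phi(A)$ when $A$ depends on $E_n$ and $B$ on the complement of $E_{2n}$. To get (H1), let $B$ be the event that $E_{2n+1}\setminus E_{2n}$ is entirely open, or entirely closed.

We treat two cases simultaneously.
\begin{itemize}[leftmargin=12mm]
\item[(Is)] $\beta\in(\beta_c,\infty)$ and $G(x)=\langle\sigma_0\sigma_x\rangle^+_\beta-\langle\sigma_0\rangle^+_\beta\langle\sigma_x\rangle^+_\beta$, in the plus state of the nearest-neighbour Ising model at zero field. In this case we set $q=2$ and $p=1-e^{-2\beta}$.
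\item[(FK)] (H1) and (H2) hold, and $G(x)=\phi(0\leftrightarrow x,\ |C_0|<\infty)$.
\end{itemize}
Write $\hat f(u)=\sum_yf(y)e^{u\cdot y}$. As in~\cite{FH26}, we define the decay rate through the convergence domain:
\[
\sK=\overline{\{u\in\R^d:\hat G(u)<\infty\}},\qquad \xi(x)=\sup_{u\in\sK}u\cdot x .
\]
We check in Section~\ref{sec:apriori} that $\sK$ is a convex body and that $\xi$ is a norm.

\subsection{Main results}
The first theorem is an exact renewal equation with a mass gap.

\begin{theorem}\label{thm:gap}
In cases \textup{(Is)} and \textup{(FK)}, for every $t\in\partial\sK$ there are functions $\rho_0,\rho_{\rm b},\sfp,\rho_{\rm f}:\Z^d\to[0,\infty)$, not identically zero, and $c,C>0$ such that
\begin{equation}\label{eq:renewal}
G=\rho_0+\sum_{j\ge0}\rho_{\rm b}*\sfp^{*j}*\rho_{\rm f},\qquad
(\rho_0+\rho_{\rm b}+\sfp+\rho_{\rm f})(y)\le Ce^{-t\cdot y-c\norm y}.
\end{equation}
The support of $\sfp$ lies in $\{y:t\cdot y>0\}$ and generates the group $\Z^d$.
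\end{theorem}

The main result follows from it.

\begin{theorem}\label{thm:OZ}
In cases \textup{(Is)} and \textup{(FK)}, $\partial\sK$ is a real-analytic hypersurface with positive principal curvatures, and $\xi$ is real-analytic on $\R^d\setminus\{0\}$. There are real-analytic functions $\Psi_0,\Psi_1,\ldots$ on $\mathbb S^{d-1}$, with $\Psi_0>0$, such that for every $k\ge1$, uniformly as $\norm x\to\infty$,
\[
G(x)=\frac{e^{-\xi(x)}}{\norm x^{(d-1)/2}}\Bigl(\sum_{j=0}^{k-1}\frac{\Psi_j(x/\norm x)}{\norm x^{j}}+O(\norm x^{-k})\Bigr).
\]
In particular, this holds with no further assumption for the truncated Ising correlation at every $\beta>\beta_c$, and for finite connections at every $p\in(p_c,1)$ when $q\in\{1,2\}$.
\end{theorem}

The case $q=1$ contains~\cite[Theorem~1.2]{AK26} and~\cite[Theorem~1.4]{FH26}. The results of~\cite{FH24,AK26,FH26} are not used in the proof.

\subsection{Idea of the proof}
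In both cases, $G(x)$ is a sum of positive weights over connected graphs containing $0$ and $x$. The only non-local factor in the weight is a power of the $\phi$-probability that all edges meeting the graph are closed.

We follow the skeleton method of~\cite{CI02,CIV08}. From~\cite{AK26} we take the idea of adjusting the radii of the cells so that the graph can be cut cheaply into pieces. There, the cost of cutting is controlled by a volume bound, which fails with stretched-exponential probability. We use instead a bound on the size of an enclosing surface, which has an exponential tail. Since $d\ge3$, isoperimetry then shows that almost all cells of size $K$ along the surface contain $o(K^2)$ vertices of the graph. This suffices to cut them out at cost $e^{o(K)}$.

It remains to control the interaction between distant parts of the graph. Weak mixing does not apply directly, because information can travel along the graph. We arrange that the graph is a long straight segment near each cone-point, and prove that weak mixing survives in the presence of a line. A block version of disagreement percolation then shows that the interaction decays exponentially in the number of intermediate cone-points. By FKG the interaction is attractive, so expanding it gives a renewal equation with nonnegative terms.

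\subsection{Extensions}
For $q\notin\{1,2\}$ our result is conditional. We do not know how to verify (H1) and (H2) for all $p>p_c$; this includes the problem of supercritical sharpness for these models. We also leave open the covariances of general local observables in the ordered Potts phases.

\subsection{Definitions and inputs}
The letters $c,C$ denote positive constants that may vary. For $V\subset\Z^d$, let $\overline V$ be the set of edges meeting $V$, and let $\ext V$ be the set of vertices outside $V$ with a neighbour in $V$. Two vertices at distance $1$ are called $*$-adjacent. A set \emph{encloses} $V$ if it meets every infinite self-avoiding path starting in $V$.

We use freely the domain Markov property, finite energy, the FKG inequality, and the monotonicity of FK measures in the boundary condition and in the conditioning~\cite{Gri06}. We also need two geometric facts.
\begin{itemize}[leftmargin=12mm]
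\item[(T)] If $Y\subset\Z^d$ and its complement are connected, then $\ext Y$ is $*$-connected~\cite{Tim13}. This applies to every component $Y$ of the complement of a connected set.
\item[(I)] If $H\subset\Lambda_n$, at least $c\min(|H|,|\Lambda_n\setminus H|)^{(d-1)/d}$ edges join $H$ to $\Lambda_n\setminus H$~\cite{BL91}.
\end{itemize}

Let $\cU_r(z)$ be the event that, in the restriction of $\omega$ to $E_{10r}(z)$, some path joins $\Lambda_r(z)$ to $\partial\Lambda_{10r}(z)$, and exactly one cluster meets both $\Lambda_{3r}(z)$ and $\partial\Lambda_{4r}(z)$. We call this cluster the \emph{giant}. The definition gives:
\begin{itemize}[leftmargin=12mm]
\item[(G)] On $\cU_r(z)\cap\cU_{r'}(z')$, with $|z-z'|\le r$ and $r/2\le r'\le2r$, the two giants intersect.
\end{itemize}
The event $\cU_r$ holds if the event in (H2) holds in every box $\Lambda_{\lfloor r/2\rfloor}(y)$ with $y\in\Lambda_{11r}$. Together with (H1) and a monotone coupling, this gives, for every $\zeta$ and every event $A$ depending on $E_{10r}$,
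\begin{equation}\label{eq:input}
|\phi^\zeta_{20r}(A)-\phi(A)|\le Ce^{-cr},\qquad \phi^\zeta_{20r}(\cU_r)\ge1-Ce^{-cr}.
\end{equation}
In case (Is) we also use the bound $G(x)\le e^{-c\norm x}$ of~\cite[Theorem~1.1]{DGR20}.

Given $r$, a \emph{site} is a vertex $z$ of the lattice $r\Z^d$, and its \emph{block} is $(z+[0,r)^d)\cap\Z^d$. A random set of sites is \emph{$\eps$-sparse} if it contains any given $m$ sites with probability at most $\eps^m$, for every $m$.

\section{A priori surface control for long finite clusters}\label{sec:apriori}
We first put the two models in a common form, and then bound the size of an enclosing surface.

\subsection{A common representation}
An \emph{animal} is a finite nonempty connected subgraph $\gamma$ of $\Z^d$ with labelled edges. In case (Is), the labels are $1$ and $2$, and $\partial\gamma$ is the set of vertices incident to an odd number of edges labelled $1$. In case (FK), all labels are $1$, and every condition on $\partial\gamma$ is to be ignored. Let $\cA(u,v)$ be the set of animals containing $u,v$ with $\partial\gamma=\{u\}\triangle\{v\}$.

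Put $\Phi(V)=\phi(\overline V\text{ is closed})$. For an animal with vertex set $V=V(\gamma)$, define
\begin{equation}\label{eq:W}
W(\gamma)=q^{1-|V|}\,\sw(\gamma)\,\chi^{|\overline V|}\,\Phi(V)^\alpha .
\end{equation}
Here $\sw(\gamma)$ is the product of a factor $\sw_i$ for each edge labelled $i$, and
\begin{align*}
\text{(FK):}&\quad \sw_1=p/(1-p),\quad\chi=1,\quad\alpha=1;\\
\text{(Is):}&\quad \sw_1=\sinh2\beta,\quad \sw_2=\cosh2\beta-1,\quad\chi=e^{2\beta},\quad\alpha=2.
\end{align*}
We write $W(\cB)=\sum_{\gamma\in\cB}W(\gamma)$. By finite energy, changing $k$ vertices, edges or labels changes $W(\gamma)$ by a factor at most $C^k$.

In case (Is), let $\sigma,\sigma'$ be independent samples of the plus state. Mark the edges independently with probability $1-e^{-4\beta}$. Let $\varpi$ be the set of marked edges $uv$ with $\sigma_u=\sigma_v=-\sigma'_u=-\sigma'_v$.

The animals below are the clusters of the double random current~\cite{A82}, and $\varpi$ is a cluster-swapping percolation; see~\cite{EHL26} and the references there. We compare the two through the coupling of currents with FK percolation from~\cite{LW16,ADTW19}.

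\begin{lemma}\label{lem:rep}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G(x)=W(\cA(0,x))$.
\item For all vertices $u,v$ and every set $A$, the animals containing $u,v$ with $\partial\gamma=A$ have total weight at most $G(v-u)$.
\item Let $\pi_1,\ldots,\pi_m$ be animals whose vertex sets $U_i$ are at mutual distance at least $2$. Let $U=\bigcup_iU_i$, and let $Q$ be a set of labelled edges, each with exactly one endpoint in $U$. Consider the $\gamma\in\cA(0,x)$ that contain $U$ and whose labelled edges meeting $U$ are exactly those of $Q$ and of the $\pi_i$. Their total weight is at most
\[
C^{1+|Q|}\Bigl(\frac{\Phi(U)}{\prod_i\Phi(U_i)}\Bigr)^{\alpha}\prod_iW(\pi_i).
\]
\item In case \textup{(Is)}, $W(\cB)\le2\,\Pp(\text{some }\gamma\in\cB\text{ has all its edges in }\varpi)$ for every $\cB\subset\cA(0,x)$. Moreover, $2\,\Pp(u\leftrightarrow v\text{ in }\varpi)\le G(v-u)$ for $u\ne v$.
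\end{enumerate}
\end{lemma}

\begin{proof}
In case (FK), closing the edges of $\gamma$ shows that $W(\gamma)$ is the probability that $\gamma$ is a cluster. This gives (a) and (b). The weight in (c) is at most $C^{|Q|}$ times the probability that every $\pi_i$ is a cluster, and this probability is computed in the same way.

In case (Is), work first in a box $\Lambda$ with $\sigma=\sigma'=1$ on $\partial\Lambda$. Put $\tau_u=(\sigma_u-\sigma'_u)/2$ and $\mathbf S_u=((\sigma_u+\sigma'_u)/2,\tau_u)$, so that $\mathbf S_u\in\{(\pm1,0),(0,\pm1)\}$. The covariance of $\sigma_0$ and $\sigma_x$ is $2\langle\tau_0\tau_x\rangle$. The Boltzmann factor of an edge $uv$ is
\[
e^{2\beta\mathbf S_u\cdot\mathbf S_v}=1+\sw_1\,\mathbf S_u\cdot\mathbf S_v+\sw_2\,(\mathbf S_u\cdot\mathbf S_v)^2 .
\]
Expanding writes $2\langle\tau_0\tau_x\rangle$ as a sum over labellings $\eta$ of the edges by $0,1,2$. Each term is nonnegative, because every monomial in the coordinates of the spins has a nonnegative sum.

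Let $\gamma$ be the component of $0$ in $\{\eta\ne0\}$, with vertex set $V$. In a non-zero term, all spins of $\gamma$ lie on one axis. Because of the factor $\tau_0$ it is the second axis, so $\gamma$ avoids $\partial\Lambda$. Since $|\partial\gamma|$ is even, the sum over the signs of these spins vanishes unless $\gamma\in\cA(0,x)$. Resumming the edges outside $\overline V$, we find that such a $\gamma$ contributes
\[
W_\Lambda(\gamma):=2^{1+|V|}\,\sw(\gamma)\,(Z_V/Z_\varnothing)^2,
\]
where $Z_V$ is the Ising partition function with $V$ and $\overline V$ deleted. By the Edwards--Sokal coupling, the wired probability in $\Lambda$ that $\overline V$ is closed equals $e^{-\beta|\overline V|}2^{|V|}Z_V/Z_\varnothing$. It increases to $\Phi(V)$ as $\Lambda\uparrow\Z^d$. Hence $W_\Lambda(\gamma)\uparrow W(\gamma)$ for every animal, and (a) follows by monotone convergence.

For (c), bound the sum by the sum over all $\eta$ with the prescribed restriction to $\overline U$. Resum the other edges and take absolute values. At most $2^{1+|U_i|}$ spin configurations on $U_i$ contribute. We obtain at most
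\[
2\,\sw(Q)\,(Z_U/Z_\varnothing)^2\prod_i2^{1+|U_i|}\sw(\pi_i),
\]
which gives (c) in the limit.

For (b) and (d), condition on $D=\{y:\tau_y\ne0\}$. Then $\tau$ is a free Ising model on $D$ at inverse temperature $2\beta$, and $\varpi$ is its FK representation. Let $Z^D$ be its partition function. Let $\cB$ be a finite set of animals containing $u$, all with $\partial\gamma=A$. The computation above, made for each fixed $D$, gives
\[
W_\Lambda(\cB)=2\,\mathbb E_\Lambda\Bigl[\mathbf 1_{\{u\in D\}}\frac{2^{|D|}}{Z^D}\sum_\eta\sw(\eta)\Bigr].
\]
The sum runs over the labellings of the edges of $D$ with $\partial\eta=A$ in which the component of $u$ belongs to $\cB$.

Open the edges with $\eta\ne0$, and open each other edge of $D$ independently with probability $1-e^{-2\beta}$. Note that $\sw_2+1-e^{-2\beta}=\sw_1$. A configuration with $o$ open edges, $o'$ closed edges and $k$ clusters has at most $2^{o-|D|+k}$ subgraphs whose set of odd vertices is $A$. It therefore receives a total weight of at most
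\[
e^{-2\beta o'}(2\sinh2\beta)^o\,2^k/Z^D,
\]
which is its FK probability. Thus
\[
W_\Lambda(\cB)\le2\,\Pp_\Lambda(u\in D,\ \text{some }\gamma\in\cB\text{ has all its edges in }\varpi).
\]
Also $\Pp_\Lambda(u\in D,\ u\leftrightarrow v\text{ in }\varpi)=\langle\tau_u\tau_v\rangle$. Let $\Lambda\uparrow\Z^d$ in these bounds for local events, and then take increasing unions. This proves (b) and (d).
\end{proof}

\subsection{The surface bound}
Let $\per(\gamma)$ be the smallest cardinality of a connected set $\Gamma\subset\Z^d$ enclosing $V(\gamma)$. The animal lies in the bounding box of $\Gamma$, so its diameter is less than $\per(\gamma)$. The next proof adapts the block argument of Kesten and Zhang~\cite{KZ90}; see also~\cite{GP20}.

\begin{proposition}\label{prop:per}
For all $x$ and $m$, we have $W(\{\gamma\in\cA(0,x):\per(\gamma)\ge m\})\le Ce^{-cm}$.
\end{proposition}

\begin{proof}
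We first define good sites so that, for any given $\eps$, the bad sites are $\eps$-sparse when $r$ is large. In case (FK), $z$ is good if $\cU_r(z)$ holds, and sparseness follows from~\eqref{eq:input}.

In case (Is), obtain $\sigma,\sigma'$ from independent samples $\omega,\omega'$ of $\phi$, giving the sign $+$ to infinite clusters and independent uniform signs to the others. Suppose that both samples satisfy $\cU_r(z)$. \emph{Normalise} $\sigma$ and $\sigma'$ by multiplying each by the sign of its giant at $z$, and define $\varpi^z$ like $\varpi$ from the normalised spins. Call $z$ good if both samples satisfy $\cU_r(z)$ and no path of $\varpi^z$ joins $\Lambda_r(z)$ to $\partial\Lambda_{3r}(z)$. When both giants belong to infinite clusters, $\varpi^z=\varpi$. By Lemma~\ref{lem:rep}(d),
\[
\Pp(z\text{ is bad})\le2\phi(\cU_r^c)+2\phi(\Lambda_r\nleftrightarrow\infty)+\sum_{u\in\Lambda_r,\,v\in\partial\Lambda_{3r}}G(v-u)\xrightarrow[r\to\infty]{}0 .
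\]
On $\cU_r(z)$, a cluster meeting $\Lambda_{3r}(z)$ either contains the giant, whose diameter exceeds $8r$, or lies in $\Lambda_{4r}(z)$. Condition on $\omega,\omega'$ and on the signs of all clusters of diameter more than $8r$. The normalised signs of the remaining clusters are still independent and uniform. Hence, given $\omega,\omega'$, sites at mutual distance more than $40r$ are bad independently, and the conditional probability for $z$ depends only on the edges of $E_{10r}(z)$. Sparseness now follows from~\eqref{eq:input}.

Fix $\eps$ small. By the Peierls argument, almost surely every $*$-connected set of bad sites is finite and there is an infinite path of good sites. Let $\mathcal I$ be the set of good sites whose giants belong to infinite clusters. By (G), $\mathcal I$ contains that path, and every good neighbour of a site of $\mathcal I$ is in $\mathcal I$.

Animals of diameter at most $8r$ have bounded $\per(\gamma)$, so let $\gamma\ni0$ have larger diameter. Suppose that $\gamma$ is a cluster of $\omega$ in case (FK), or has all its edges in $\varpi$ in case (Is). Then no site whose block meets $\gamma$ is in $\mathcal I$. All these sites therefore lie in the component $X$ of $0$ in the complement of $\mathcal I$.

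Let $Y$ be an infinite component of the complement of $X$. Each site of $\ext Y$ lies in $X$ and has a neighbour in $\mathcal I$, so it is bad. By (T), $\ext Y$ is $*$-connected, hence finite, and so it encloses $X$. The union of the boxes $\Lambda_r(z)$, $z\in\ext Y$, is then connected and encloses $V(\gamma)$. Consequently $\per(\gamma)\le(3r)^d|\ext Y|$.

There are at most $C^k$ sets of $k$ sites that are $*$-connected and enclose $0$, and each is entirely bad with probability at most $\eps^k$. Summing over $k\ge m/(3r)^d$ proves the claim, by Lemma~\ref{lem:rep}(d) in case (Is).
\end{proof}

The proposition gives $G(x)\le Ce^{-c\norm x}$, and a single path gives $G(x)\ge ce^{-C\norm x}$. Thus $\sK$ is a compact convex neighbourhood of $0$ with the symmetries of the lattice, and $\xi$ is a norm. The convex function $\hat G$ is bounded on $(1-\eps)\sK$, so for every $\eps\in(0,1)$,
\begin{equation}\label{eq:rough}
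G(x)\le C_\eps e^{-(1-\eps)\xi(x)} .
\end{equation}

\section{Mixing in the presence of a line of closed edges}\label{sec:mixing}
This section controls the factor $\Phi$. The principle that weak mixing survives along a one-dimensional obstacle is familiar from planar models~\cite{MOS94,Ott25}.

\subsection{A single line}
Let $\Sigma$ be a finite vertex set and $F\supset\overline\Sigma$ a finite edge set. A configuration on $F$ \emph{seals} $\Sigma$ if at most one of its clusters contains both a vertex of $\Sigma$ and an endpoint of an edge outside $F$.

\begin{lemma}\label{lem:seal}
Divide the components of $\Z^d\setminus\Sigma$ into two classes. Under $\phi$, or under $\phi_n^\zeta$ with $F\subset E_n$, condition on a configuration on $F$ that seals $\Sigma$. Then the edges in one class are independent of those in the other. Moreover, the law of the edges in the bounded components does not depend on $\zeta$.
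\end{lemma}

\begin{proof}
In finite volume, contract the open edges of $F$ and delete its closed edges. A contracted cluster incident to remaining edges of both classes must meet $\Sigma$. Hence the two remaining graphs share at most one vertex, where we count the boundary wiring with the unbounded component. The number of clusters is then additive up to a constant, and the weight factorises. The statement for $\phi$ follows by taking limits.
\end{proof}

A \emph{line} is a set $\cL=y+\Z e_1$ with $y\in\Z^d$. Write $\phi^\zeta_{n,S}$ for $\phi^\zeta_n$ conditioned on $S\cap E_n$ being closed.

\begin{lemma}\label{lem:line}
As $r\to\infty$, uniformly over lines $\cL$ and sets $S\subset\overline{\cL}$,
\[
\sum_{e\in E_{11r}}\bigl(\phi^1_{20r,S}(\omega_e)-\phi^0_{20r,S}(\omega_e)\bigr)\to0,\qquad\phi^0_{20r,S}(\cU_r)\to1 .
\]
\end{lemma}

\begin{proof}
Let $h=\lfloor\sqrt r\rfloor$. Call an integer $s\in[3r,19r]$ \emph{admissible} if $|s-\dist(0,\cL)|\ge h$. Then $\cL$ either stays at distance at least $h$ from $\Sigma=\partial\Lambda_s$, or crosses it at two points $z_\pm$ at distance at least $h$ from the faces parallel to $\cL$.

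\emph{Claim.} There is $\kappa>0$ with the following property. For large $r$ and admissible $s$, there is a set $F$ with $\overline\Sigma\subset F\subset E_{s+h}\setminus E_{s-h}$ such that any two measures $\phi^\zeta_{s+h,S}$ and $\phi^{\zeta'}_{s+h,S}$ can be coupled to agree on $F$ and seal $\Sigma$ with probability at least $\kappa$.

To prove the claim, fix a large multiple $m$ of $30$, and take $r$ much larger. Let
\[
\Sigma'=\{z\in\Sigma:\dist(z,\cL)\ge m\},\qquad k(z)=\lfloor\min(h,\dist(z,\cL))/30\rfloor .
\]
The set $\Sigma'$ is connected because $d\ge3$. Put $F=F'\cup F''$, where
\[
F'=\bigcup_{z\in\Sigma'}E_{10k(z)}(z),\qquad F''=E_{2m}(z_+)\cup E_{2m}(z_-),
\]
and $F''=\varnothing$ if there is no crossing. The boxes $\Lambda_{20k(z)}(z)$ lie in $\Lambda_{s+h}\setminus\cL$. Couple the two measures monotonically between the free and wired ones. By~\eqref{eq:input}, the two configurations agree on $F'$ and satisfy $\cU_{k(z)}(z)$ for all $z\in\Sigma'$, except with probability at most
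\[
\sum_{z\in\Sigma'}Ce^{-ck(z)}\le Ce^{-cm}+Cr^de^{-ch}\le\tfrac12 .
\]
On this event, (G) shows that the giants form one connected graph $\mathcal G$, which avoids $\cL$.

Now resample each configuration given its restriction to $F'\setminus F''$. With probability at least $c(m)>0$, in both configurations the edges of $F''$ meeting $\cL$ are closed and the other edges of $F''$ are open. Then $\mathcal G$ is still open, and the points $z_\pm$ are isolated. Each punctured box $\Lambda_{2m}(z_\pm)\setminus\cL$ is connected by open edges, and it meets $\mathcal G$ because it contains the giant of some $z\in\Sigma'$.

Consider an open path in $F$ from $\Sigma$ to an endpoint of an edge outside $F$. If it visits a punctured box, it is connected to $\mathcal G$. Otherwise it starts at some $z\in\Sigma'$, was open before the resampling, and reaches $\partial\Lambda_{10k(z)}(z)$; so it meets $\mathcal G$. Thus $\Sigma$ is sealed, and the claim is proved.

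Fix $e\in E_{11r}$. The function $\Delta(n)=\phi^1_{n,S}(\omega_e)-\phi^0_{n,S}(\omega_e)$ is nonincreasing. Apply the claim to the wired and free measures, with an admissible $s\ge12r$. Given the configurations on $F$, the two conditional probabilities that $e$ is open differ by at most $\Delta(s-h)$. When the coupling succeeds they are equal, by Lemma~\ref{lem:seal}. So $\Delta(s+h)\le(1-\kappa)\Delta(s-h)$. Using $c\sqrt r$ disjoint shells gives $\Delta(20r)\le e^{-c\sqrt r}$, and the first limit follows.

Similarly, reveal $c\sqrt r$ disjoint admissible shells between $\partial\Lambda_{4r}$ and $\Lambda_{3r}$, from the outside in. With probability at least $1-e^{-c\sqrt r}$, one of the surfaces is sealed. All open paths from $\Lambda_{3r}$ to $\partial\Lambda_{4r}$ are then connected to one another in $E_{4r}$. Finally, take a line $\cL'$ that meets $\Lambda_{r/2}$ and is at distance at least $r/3$ from $\cL$. With probability tending to $1$, $\cU_{\lfloor r/100\rfloor}(z)$ holds for all $z\in\cL'\cap\Lambda_{11r}$. By (G), there is then an open path from $\Lambda_r$ to $\partial\Lambda_{10r}$.
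\end{proof}

\subsection{Disagreement percolation}
Let $S,T$ be finite edge sets. A site $z$ is \emph{regular} if $T\cap E_{20r}(z)=\varnothing$ and $S\cap E_{20r}(z)\subset\overline\cL$ for some line $\cL$. The \emph{cell} of $z$ consists of the edges $\{y,y+e_i\}$ with $y$ in the block of $z$, and we call $z$ the site of these edges. The next result is a block version of disagreement percolation~\cite{BM94}; see~\cite{Ott25} for a related bound.

\begin{proposition}\label{prop:dis}
For every small $\eps>0$ there is $r$ with the following property. For all $S,T$, there is an $\eps$-sparse random set of ``bad'' sites such that, for every edge $e$,
\[
\phi(\omega_e=0\mid S\cup T\text{ closed})-\phi(\omega_e=0\mid S\text{ closed})
\]
is at most the probability that a path of irregular or bad sites joins the site of some edge of $T$ to the site of $e$.
\end{proposition}

\begin{proof}
Attach independent uniform variables to the edges, and fix an order within each cell. To sample a measure along a sequence of cells, visit their edges in turn. Open an edge if its variable is less than its conditional probability of being open, given the earlier outcomes.

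Call a regular site $z$ \emph{good} if, for \emph{every} ordering of the cells meeting $E_{20r}(z)$, the samples of the free and wired measures on $\Lambda_{20r}(z)$, with $S$ closed, agree on $E_{11r}(z)$ and satisfy $\cU_r(z)$. Call it bad otherwise. For each ordering, the free sample lies below the wired one, and the number of orderings does not depend on $r$. By Lemma~\ref{lem:line}, the probability of being bad therefore tends to $0$ as $r\to\infty$. Sites at mutual distance more than $40r$ are independent, so the bad sites are $\eps$-sparse for large $r$.

We sample $\omega\sim\phi(\cdot\mid S\text{ closed})$ and $\omega'\sim\phi(\cdot\mid S\cup T\text{ closed})$ with the same variables, in an adaptive order. Let $F_z$ be the union of the cells of the sites within distance $10r$ of $z$, so that $E_{10r}(z)\subset F_z\subset E_{11r}(z)$. To \emph{test} $z$, sample the cells of $F_z$ that have not yet been sampled. The site \emph{passes} if it is regular, $\omega=\omega'$ on $F_z$, and $\cU_r(z)$ holds.

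A good site always passes. Indeed, by monotonicity and induction, on the sampled edges of $E_{20r}(z)$ both $\omega$ and $\omega'$ lie between the free and wired samples for the order actually used.

Test the sites of the edges of $T$, which all fail, and keep testing the neighbours of failed sites. Each choice depends only on variables already used, so the sampling is valid. The set $X$ of failed sites consists of irregular or bad sites, and is almost surely finite. It suffices to show the following: if the site of $e$ is not in $X$, then $\omega_e$ and $\omega'_e$ have the same conditional law when the exploration ends.

Let $Y$ be the component of the site of $e$ in the complement of $X$, and let $Y_1,\ldots,Y_k$ be the components of the complement of $Y$. Each $\ext Y_a$ consists of sites that passed, and is $*$-connected by (T). Let $\Sigma_a$ be the union of their blocks and $F^a$ the union of their sets $F_z$. By (G), the common configuration on $F^a$ seals $\Sigma_a$.

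Suppose that the cell of a site $y\in Y$ was sampled during the test of $z$. Either $z$ is in some $\ext Y_a$, or $z\notin Y$ and a shortest path from $y$ to $z$ meets some $\ext Y_a$. In both cases the cell lies in $F^a$. So if $e$ was sampled, then $\omega_e=\omega'_e$. Otherwise, every sampled edge on which $\omega$ and $\omega'$ differ has its site in some $Y_a$, and is separated from $e$ by $\Sigma_a$. Change these edges for one $a$ at a time. By Lemma~\ref{lem:seal}, the conditional law of $e$ does not change.
\end{proof}

For finite vertex sets $V,V',V''$, define
\[
J(V,V',V'')=\log\frac{\Phi(V\cup V'\cup V'')\,\Phi(V')}{\Phi(V\cup V')\,\Phi(V'\cup V'')} .
\]
Close the edges of $\overline{V''}$ one at a time. Put $T=\overline V$, and let $S_e$ be the union of $\overline{V'}$ and the edges of $\overline{V''}$ preceding $e$. By FKG and finite energy,
\begin{equation}\label{eq:J}
0\le J(V,V',V'')\le C\sum_{e\in\overline{V''}}\bigl[\phi(\omega_e=0\mid S_e\cup T\text{ closed})-\phi(\omega_e=0\mid S_e\text{ closed})\bigr].
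\end{equation}
When $V'=\varnothing$, every irregular site is within distance $20r$ of $V\cup V''$. The path in Proposition~\ref{prop:dis} then contains a path of at least $\dist(V,V'')/r-C$ bad sites ending within distance $21r$ of $V''$. Counting such paths gives
\begin{equation}\label{eq:far}
J(V,\varnothing,V'')\le C|V''|^2e^{-c\dist(V,V'')} .
\end{equation}

\section{Extension of the Ornstein--Zernike theory}\label{sec:OZ}
Fix $t\in\partial\sK$; constants may now depend on $t$. By symmetry, assume that $t_1=\max_i|t_i|$. The \emph{height} of $y$ is $t\cdot y$. Write $n=\norm x$, and call a family of subsets of $\cA(0,x)$ \emph{negligible} if their weights are at most $Ce^{-t\cdot x-cn}$.

If $t\cdot x\le\xi(x)/2$, all of $\cA(0,x)$ is negligible by~\eqref{eq:rough}. We therefore assume that $t\cdot x\ge\xi(x)/2$ and that $n$ is large. By Proposition~\ref{prop:per}, we can fix $M$ so that the complement of
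\[
\cA_M=\{\gamma\in\cA(0,x):\per(\gamma)\le Mn\}
\]
is negligible.

\subsection{Coarse-graining}
\subsubsection{Skeleton}
Let $K$ be a large integer. Put $b=K^{7/8}$, $a=\xi(e_1)$ and $\sB(z,s)=\{y\in\Z^d:\xi(y-z)\le s\}$. Until $K$ is fixed, constants do not depend on it, and $\eps_K$ denotes a quantity tending to $0$ as $K\to\infty$. We always take $n$ large in terms of $K$.

\paragraph{Fat vertices.}
For $\gamma\in\cA_M$, fix a connected set $\Gamma$ enclosing $V(\gamma)$ with $|\Gamma|\le Mn$. Let $H$ be the set of all vertices that $\Gamma$ encloses. A vertex of $H$ with a neighbour outside $H$ belongs to $\Gamma$. Call $z\in\Z^d$ \emph{fat} if
\[
|H\cap\sB(z,2K)|>K^{7/4}.
\]
Let $\mathcal F$ be the finite set of fat vertices, and $\partial\mathcal F$ the set of those with a non-fat neighbour. Let $\mathcal S$ be a maximal subset of $\partial\mathcal F$ with mutual $\xi$-distances greater than $K$.

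For $z\in\partial\mathcal F$, the box $\Lambda_{CK}(z)$ contains at least $K^{7/4}$ vertices of $H$, and at least $K^{7/4}$ of its complement. By (I), and since $d\ge3$, it contains at least $cK^{7/6}$ vertices of $\Gamma$. For $z\in\mathcal S$ these boxes have bounded overlap. Hence
\begin{equation}\label{eq:seeds}
|\mathcal S|\le CnK^{-7/6}.
\end{equation}

\paragraph{The algorithm.}
Start with $O_0=\varnothing$, and write $\mathcal C_i=\{0\}\cup\mathcal F\cup O_i$. For $i=1,2,\ldots$, proceed as follows, making all choices by a fixed rule.
\begin{enumerate}
\item Choose $x_i\in V(\gamma)\cap\ext\mathcal C_{i-1}$ that is joined to the complement of $\sB(x_i,K)$ by a path of $\gamma$ avoiding $\mathcal C_{i-1}$. If there is none, stop and put $m=i-1$.
\item Choose $K_i\in[K+b,K+2b]$ so that at most $Cb$ edges of $\gamma$ leave $\sB(x_i,K_i)$ or $\sB(x_i,K_i+b)$.
\item Let $\pi_i$ be the component of $x_i$ in the labelled subgraph of $\gamma$ induced on $\sB(x_i,K_i)\setminus O_{i-1}$. Put $O_i=O_{i-1}\cup\sB(x_i,K_i+b)$.
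\end{enumerate}
Step 2 is possible by averaging over $K_i$. Indeed, $x_i$ is not fat, so at most $2db^2$ edges of $\gamma$ meet $\sB(x_i,2K)$. Each of them leaves $\sB(x_i,s)$ only for $s$ in an interval of length at most $a$.

The sets $U_i=V(\pi_i)$ are at mutual $\xi$-distance more than $b$, and each contains a vertex $y$ with $K<\xi(y-x_i)\le2K$. Let $Q_i$ be the set of edges of $\gamma$ with exactly one endpoint in $U_i$. Such an edge leaves $\sB(x_i,K_i)$ or enters an earlier ball $\sB(x_j,K_j+b)$. Therefore
\begin{equation}\label{eq:cut}
\textstyle\sum_i|Q_i|\le Cbm .
\end{equation}

\paragraph{The entropy estimate.}
\begin{lemma}\label{lem:entropy}
We have $m\le Cn/K$. As $\gamma$ ranges over $\cA_M$, the set $\{x_1,\ldots,x_m\}$ takes at most $e^{\eps_Kn}$ values.
\end{lemma}

\begin{proof}
Traverse $\Gamma$ by a walk of at most $2Mn$ steps, and record every $K$-th position. Since $\Gamma\subset\Lambda_{Mn}$, there are at most $(Cn)^d(CK^d)^{Cn/K}$ possible records. Each $x_i$ lies in $H$ and is not fat, so it is within distance $CK$ of $\Gamma$, and hence of a recorded position. The $x_i$ are at mutual $\xi$-distance more than $K$. Each recorded position thus has a bounded number of them nearby, and these can be chosen in at most $K^C$ ways.
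\end{proof}

\paragraph{The energy estimate.}
\begin{lemma}\label{lem:energy}
The animals in $\cA_M$ with a given value of $m$ have total weight at most $e^{-Km+\eps_Kn}$.
\end{lemma}

\begin{proof}
Fix the set of the $x_i$. For each $i$, fix $Q_i$, with its labels and its endpoints in $U_i$, and fix $U_i\cap\{0,x\}$. By~\eqref{eq:cut}, this can be done in at most $K^{Cbm}=e^{\eps_Kn}$ ways. These data determine every $\partial\pi_i$.

For large $K$, \eqref{eq:far} gives $\Phi(\bigcup_iU_i)\le2^m\prod_i\Phi(U_i)$. By Lemma~\ref{lem:rep}(c), the animals with these data and with given $\pi_1,\ldots,\pi_m$ have weight at most $C^{1+bm}\prod_iW(\pi_i)$. By Lemma~\ref{lem:rep}(b) and~\eqref{eq:rough}, the sum of $W(\pi_i)$ over the possible $\pi_i$ is at most
\[
\sum_{K<\xi(y)\le2K}G(y)\le e^{-(1-\eps_K)K}.
\]
Lemma~\ref{lem:entropy} completes the proof.
\end{proof}

\subsubsection{Geometry of typical trees}
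\begin{lemma}\label{lem:tree}
For every $\gamma\in\cA_M$ there is a tree $\mathfrak T$, drawn in $\R^d$ with straight edges, whose total $\xi$-length is at most $Km+\eps_Kn$, and such that the vertices within $\xi$-distance $3K$ of $\mathfrak T$ enclose $V(\gamma)$.
\end{lemma}

\begin{proof}
Take as nodes $0$, the points of $\mathcal S$ and the $x_i$. Each $x_i$ is within $\xi$-distance $K+3b+a$ of $0$, of a point of $\mathcal S$, or of an earlier $x_j$. Join it to one such node. This gives a forest with at most $|\mathcal S|+1$ components. As long as two components have nodes within $\xi$-distance $10K$, join them by an edge. By~\eqref{eq:seeds} and Lemma~\ref{lem:entropy}, the total length is at most
\[
m(K+3b+a)+10K|\mathcal S|\le Km+\eps_Kn .
\]

Every $y\in(V(\gamma)\setminus\mathcal F)\cup\partial\mathcal F$ is within $\xi$-distance $3K$ of a node. This is clear if $y\in\mathcal C_m$. Otherwise, follow $\gamma$ from $y$ towards $0$, and let $y'$ be the last vertex before the first visit to $\mathcal C_m$. Then $y'$ is within $\xi$-distance $K+3b+a$ of a node, and $y\in\sB(y',K)$ because the algorithm stopped.

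Consider the component of $V(\gamma)\cup\mathcal F$ containing $0$, and let $Y$ be the infinite component of its complement. The set $\ext Y$ encloses $V(\gamma)$, lies in $(V(\gamma)\setminus\mathcal F)\cup\partial\mathcal F$, and is $*$-connected by (T). All nodes within $\xi$-distance $3K$ of it therefore belong to one component of the forest. Take this component as $\mathfrak T$.
\end{proof}

Call $z\in\Z^d$ a \emph{neck} of $\gamma$ if $V(\gamma)\subset z+\mathcal N$, where
\[
\mathcal N=\{y\in\R^d:\xi(y)\le5|t\cdot y|+20K\}.
\]

\begin{proposition}\label{prop:necks}
Fix $K$ large enough. For every $L\ge1$ there is $c_L>0$ such that, outside a negligible set, every $\gamma\in\cA(0,x)$ has at least $c_Ln$ necks whose heights lie in $[L,t\cdot x-L]$ and differ pairwise by at least $L$.
\end{proposition}

\begin{proof}
Let $h=t\cdot x\ge cn$. By Lemma~\ref{lem:energy}, the animals with $Km\ge1.01h$ are negligible for large $K$. For the other animals in $\cA_M$, the tree $\mathfrak T$ has length at most $1.02h$.

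The rays from $0$ in direction $-e_1$ and from $x$ in direction $e_1$ come within $\xi$-distance $3K$ of $\mathfrak T$. Since $|t\cdot y|\le\xi(y)$, the heights of $\mathfrak T$ cover $I=[3K,h-3K]$. Let $\nu$ be the image under the height map of the $\xi$-length measure on $\mathfrak T$. Then $\nu'=\nu-\mathrm{Leb}|_I$ is a nonnegative measure of mass at most $0.03h$. It dominates Lebesgue measure on the heights attained at least twice.

By the Hardy--Littlewood maximal inequality, the condition
\begin{equation}\label{eq:max}
\nu'([s-u,s+u])\le u/2\qquad\text{for all }u\ge0
\end{equation}
fails on a set of $s$ of measure at most $12\nu'(\R)$. It thus holds on a subset of $I$ of measure at least $h/2$. It suffices to find a neck at height $s+O(1)$ for each such $s$.

Take $z\in\mathfrak T$ at height $s$, and any $y\in\mathfrak T$. Put $u_0=|t\cdot(y-z)|$, and let $u$ be the maximum of $|t\cdot(y'-z)|$ over the points $y'$ of the arc from $z$ to $y$. The arc covers an interval of heights of length $u-u_0$ twice. So~\eqref{eq:max} gives $u-u_0\le u/2$, and
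\[
\xi(y-z)\le\nu([s-u,s+u])\le5u/2\le5|t\cdot(y-z)| .
\]
The same inequality holds with an added $18K$ for all $y$ within $\xi$-distance $3K$ of $\mathfrak T$.

Now let $y\in V(\gamma)$. By convexity, there is a ray from $y$, orthogonal to $t$, along which $\xi(\cdot-z)$ does not decrease. By Lemma~\ref{lem:tree}, applied to a lattice path following the ray, it comes within $\xi$-distance $3K+C$ of $\mathfrak T$. Hence $\xi(y-z)\le5|t\cdot(y-z)|+19K$, and a lattice point nearest to $z$ is a neck.
\end{proof}

From now on $K$ is fixed, and constants may depend on it.

\subsection{Geometry of typical animals}
\subsubsection{Cone-points}
Fix $0<\delta<\min(1/5,t_1/a)$. The convex cone $\cY=\{y:t\cdot y\ge\delta\xi(y)\}$ contains $e_1$ in its interior. Let $r$ be given by Proposition~\ref{prop:dis} for an $\eps$ that depends only on $d$, $t$ and $\cY$; it is specified in the proof of Lemma~\ref{lem:chain}. Put
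\[
R=100dr,\qquad\cZ=\{0,e_1,\ldots,Re_1\}\cup\bigl((Re_1+\cY)\cap\Z^d\bigr).
\]
Thus $\cZ$ is a cone on a long stem. We have $\cZ+\cZ\subset\cZ\subset\cY$. The set $\cZ$ is connected: from any point, move far in direction $e_1$, then across to the axis, then back along it.

A vertex $v$ is a \emph{cone-point} of $\gamma\in\cA(u,u')$ if
\[
u\in v-\cZ,\qquad u'\in v+e_1+\cZ,\qquad V(\gamma)\subset(v-\cZ)\cup(v+e_1+\cZ).
\]
Comparing heights shows that $\{v,v+e_1\}$ is the only lattice edge between these two sets. It is therefore a bridge of $\gamma$, and its label is $1$. The heights of distinct cone-points differ by at least $t_1$.

\begin{theorem}\label{thm:cones}
There is $\vartheta>0$ such that the animals in $\cA(0,x)$ with fewer than $\vartheta n$ cone-points are negligible.
\end{theorem}

\begin{proof}
Since $5\delta<1$, the following holds for each fixed $L'$.
\begin{itemize}[leftmargin=12mm]
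\item[(N)] If $y\in\mathcal N\cap\Z^d$ and $|t\cdot y|$ is large enough, then $\Lambda_{L'}(y)\subset(-\cZ)\cup(e_1+\cZ)$.
\end{itemize}
Let $L_1>t_1$ be a threshold in (N) for $L'=0$.

We turn a neck $z$, with height in $[L_1,t\cdot x-L_1]$, into a cone-point. Delete the vertices $y$ of $\gamma$ with $|t\cdot(y-z)|<L_1$; they lie at bounded distance from $z$. The remaining vertices lie in $z-\cZ$ or in $z+e_1+\cZ$. Join each remaining vertex that lost an edge to $z$ or to $z+e_1$, by a self-avoiding path of bounded length inside the corresponding set. Add the edge $\{z,z+e_1\}$ with label $1$. The resulting graph is connected.

In case (Is), give the label $2$ to the other new edges. Then, for each vertex that lost an odd number of edges labelled $1$, exchange the labels $1$ and $2$ along its path. This restores the parity at all vertices other than $z$ and $z+e_1$. It is also correct at these two, because each side of the bridge has an even number of odd vertices. We obtain an animal in $\cA(0,x)$ with cone-point $z$. It differs from $\gamma$ only inside a box $\Lambda_{L_2}(z)$ of bounded size, and this box meets $\gamma$.

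Apply Proposition~\ref{prop:necks} with $L$ large in terms of $L_2$. Let $s=\lceil\vartheta n\rceil$, and let $\cB$ be the set of animals that have the $c_Ln$ necks but fewer than $s$ cone-points. For $\gamma\in\cB$, choose $s$ of these necks $z_1,\ldots,z_s$, and perform the surgery at each. By (N), the box around $z_j$ lies in $(z_i-\cZ)\cup(z_i+e_1+\cZ)$ for $i\ne j$. So the surgeries do not interfere, and every $z_i$ is a cone-point of the resulting animal $\gamma'$. By finite energy, $W(\gamma)\le C^sW(\gamma')$.

Let $v$ be a cone-point of $\gamma'$ whose height differs by at least $L$ from that of every $z_i$. Then $v\in V(\gamma)$, so $z_i-v\in\mathcal N$. By (N), all the modified boxes lie in $(v-\cZ)\cup(v+e_1+\cZ)$, and so $v$ is a cone-point of $\gamma$. It follows that $\gamma'$ has at most $Cs$ cone-points.

Given $\gamma'$, there are thus at most $2^{Cs}$ choices for $\{z_1,\ldots,z_s\}$, and then at most $C^s$ choices for $\gamma$. With $C$ independent of $\vartheta$, we get
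\[
(c_Ln/s)^s\,W(\cB)\le\binom{\lceil c_Ln\rceil}{s}W(\cB)\le C^sG(x).
\]
For small $\vartheta$ this gives $W(\cB)\le e^{-\vartheta n}G(x)$, and~\eqref{eq:rough} shows that $\cB$ is negligible.
\end{proof}

\subsubsection{Decomposition into irreducible pieces}
\paragraph{Pieces.}
Call $\gamma\in\cA(u,v)$ \emph{forward-confined} if $V(\gamma)\subset u+\cZ$, and \emph{backward-confined} if $V(\gamma)\subset v-\cZ$. Let $\gamma\in\cA(u,v)$ be backward-confined and $\gamma'\in\cA(v+e_1,u')$ forward-confined. Joining them by the edge $\{v,v+e_1\}$, labelled $1$, gives an animal $\gamma\circ\gamma'\in\cA(u,u')$. Because $\cZ+\cZ\subset\cZ$, its cone-points are exactly $v$ and those of $\gamma$ and $\gamma'$.

An animal with cone-points $v_1,\ldots,v_N$, listed by increasing height, is therefore uniquely of the form $\gamma_0\circ\cdots\circ\gamma_N$. Here the pieces $\gamma_i$ have no cone-points, and they are forward-confined for $i>0$ and backward-confined for $i<N$. Conversely, every such sequence of pieces occurs. A piece may be a single vertex.

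\paragraph{The weights.}
Put $V_i=V(\gamma_i)$ and $\lambda=\sw_1/(q\chi)$. Telescoping $\log\Phi$ in~\eqref{eq:W} gives
\begin{equation}\label{eq:fact}
W(\gamma)=\lambda^N\prod_{i=0}^NW(\gamma_i)\prod_{0\le k<l\le N}e^{J_{kl}},\qquad
J_{kl}=\alpha J(V_k,\,V_{k+1}\cup\cdots\cup V_{l-1},\,V_l).
\end{equation}
Note that $J_{kl}$ is a translation-invariant function of $\gamma_k\circ\cdots\circ\gamma_l$.

\begin{lemma}\label{lem:chain}
There are $c_0,C>0$ such that $0\le J_{kl}\le C|V_l|e^{-2c_0(l-k)}$ for all animals and all $k<l$.
\end{lemma}

\begin{proof}
We may take $k=0$ and $l=N$. By~\eqref{eq:J}, we may also assume that $j:=\lfloor N/(3R)\rfloor-1\ge1$. It is then enough to bound the probability in Proposition~\ref{prop:dis} by $e^{-j}$, when $T=\overline{V_0}$, $S\subset\overline{V(\gamma)}$ and $e\in\overline{V_N}$.

For $1\le i\le j$, let $u_i=v_{3Ri}$, and call $\{u_i+se_1:s\in\Z,\ |s|<R\}$ the $i$-th stem. The heights of the $u_i$ differ by at least $3Rt_1$. Every vertex of $\gamma$ off the $i$-th stem differs in height from $u_i$ by at least $Rt_1$. The stems thus divide the other vertices of $\gamma$, by height, into sets $X_0\supset V_0$, $X_1,\ldots,X_{j-1}$ and $X_j\supset V_N$.

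Since $|t\cdot y|\le dt_1|y|$, distinct stems are at distance at least $100r$. For $y\in X_i$ and $y'\in X_{i'}$ with $i<i'$, we likewise have
\begin{equation}\label{eq:sep}
|y'-y|\ge100r(i'-i),\qquad dt_1|y'-y|\ge t\cdot(u_{i+1}-y)\ge\delta\xi(u_{i+1}-y).
\end{equation}
Let $I_i$ be the set of sites within distance $20r$ of $X_i$. If a site $z$ is in none of the $I_i$, then $\Lambda_{20r}(z)\cap V(\gamma)$ is contained in a single stem. So $z$ is regular.

Consider a path of sites with $\ell$ steps between $I_i$ and $I_{i'}$, where $i<i'$. By~\eqref{eq:sep}, $\ell\ge2(i'-i)$, and one endpoint is within distance $C\ell r$ of $u_{i+1}$. There are thus at most $C_*^\ell$ such paths, where $C_*$ depends only on $d$, $t$ and $\cY$. We choose $\eps$ so that $\sum_{\ell\ge2k}C_*^\ell\eps^{\ell-1}\le20^{-k}$ for all $k\ge1$.

Take a self-avoiding path of irregular or bad sites from $I_0$ to $I_j$. It contains excursions from $I_{i_0}$ to $I_{i_1}$, from $I_{i_1}$ to $I_{i_2}$, and so on, where $i_0=0$, $i_s=j$, and consecutive indices are distinct. The interiors of these excursions are disjoint and consist of bad sites. By sparseness, the probability of such a path is at most
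\[
\sum_{s\ge1}\ \sum_{i_1,\ldots,i_{s-1}}20^{-(|i_1-i_0|+\cdots+|i_s-i_{s-1}|)}
\le e^{-j}\sum_{s\ge1}\Bigl(2\sum_{k\ge1}(e/20)^k\Bigr)^s\le e^{-j}.\qedhere
\]
\end{proof}

\paragraph{The renewal structure.}
We now add auxiliary randomness to obtain an exact factorisation, in the spirit of~\cite{OV18,AOV24}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
In~\eqref{eq:fact}, write $e^{J_{kl}}=1+(e^{J_{kl}}-1)$ and expand. Then $G(x)$ becomes a sum over \emph{decorated animals}. These are animals equipped with a set of pairs $k<l$, called \emph{links}, and their weights are the nonnegative numbers
\[
\lambda^N\prod_iW(\gamma_i)\prod_{\text{links }(k,l)}(e^{J_{kl}}-1).
\]
Given $\gamma$, the links are present independently, with probabilities $1-e^{-J_{kl}}$. A link $(k,l)$ \emph{covers} $v_i$ if $k<i\le l$. A decorated animal is \emph{irreducible} if all its cone-points are covered. At an uncovered cone-point the weight factorises, with a factor $\lambda$ for the bridge.

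Let $\rho_0(y)$ be the total weight of the irreducible decorated animals from $0$ to $y$. Let $\rho_{\rm f}(y)$ be the weight of those that are forward-confined. Let $\rho_{\rm b}(y+e_1)$ be $\lambda$ times the weight of those that are backward-confined, and $\sfp(y+e_1)$ be $\lambda$ times the weight of those that are both. Cutting at the uncovered cone-points gives the identity in~\eqref{eq:renewal}. The single vertex shows that none of the four functions is zero, and the support of $\sfp$ lies in $e_1+\cZ$.

For large $k$, the straight path from $0$ to $2ke_1$ is confined in both directions. So is the path through $0$, $ke_1$, $ke_1+e_i$ and $2ke_1+e_i$, for each $1\le i\le d$. Label their edges $1$ and cut them at all their cone-points. This shows that $(2k+1)e_1$ and $(2k+1)e_1+e_i$ are sums of points of the support of $\sfp$. Hence the support generates $\Z^d$.

It remains to prove that $\rho_0(x)\le Ce^{-t\cdot x-cn}$, which implies the other three bounds. By Theorem~\ref{thm:cones}, it suffices to take $\gamma\in\cA_M$ with $N\ge\vartheta n$, and to show that all its cone-points are covered with probability at most $e^{-cn}$.

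For $0<l<N$ we have $V_l\subset(v_l+\cY)\cap(v_{l+1}-\cY)$, so $|V_l|^{1/d}\le Ct\cdot(v_{l+1}-v_l)$. Also $|V_N|^{1/d}\le Mn$. Therefore $\sum_{l\ge1}|V_l|^{1/d}\le Cn$. Call $i\in\{1,\ldots,N\}$ \emph{light} if
\[
|V_l|\le\Theta e^{c_0(l-i)}\qquad\text{for all }l\ge i.
\]
A given $l$ violates this inequality for at most $C(|V_l|/\Theta)^{1/d}$ indices $i$. So for a large constant $\Theta$, at least $\vartheta n/2$ indices are light. If $i$ is light and $k<i\le l$, Lemma~\ref{lem:chain} gives
\begin{equation}\label{eq:light}
J_{kl}\le C\Theta e^{-c_0(l-k)} .
\end{equation}

Starting at the first light index, perform the following trials. At the current index $i$, reveal the links covering $v_i$ that have not yet been revealed. If none is present, the trial succeeds and we stop. Otherwise, let $l$ be the largest right end of these present links, put $\Delta=l-i+1$, and move to the first light index greater than $l$, if there is one. No present link revealed earlier covers the current cone-point, so a success produces an uncovered cone-point.

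By~\eqref{eq:light}, given the past, each trial succeeds with probability at least $c$, and $\Delta$ has a uniform exponential tail. For a small $\mu>0$, the conditional expectation of $e^{\mu\Delta}\mathbf 1_{\{\text{failure}\}}$ is therefore at most $1$. If all trials fail, their values of $\Delta$ sum to at least $\vartheta n/2$. By Markov's inequality, this has probability at most $e^{-\mu\vartheta n/2}$.
\end{proof}

The last step is a classical residue computation.

\begin{proof}[Proof of Theorem~\ref{thm:OZ}]
Apply Theorem~\ref{thm:gap} at any $t_0\in\partial\sK$. The transforms of the four functions are holomorphic for $\norm{\operatorname{Re}u-t_0}<c$. For real $u$ in this region, $\hat G(u)<\infty$ if and only if $\hat\sfp(u)<1$. In that case
\[
\hat G=\hat\rho_0+\frac{\hat\rho_{\rm b}\hat\rho_{\rm f}}{1-\hat\sfp}\qquad\text{on }u+i\R^d .
\]
Since $t_0\cdot\nabla\hat\sfp>0$, near $t_0$ the boundary $\partial\sK$ is the analytic hypersurface $\{\hat\sfp=1\}$. The Hessian of $\hat\sfp$ is positive definite, because the support of $\sfp$ spans $\R^d$. So $\partial\sK$ has positive principal curvatures, and its Gauss map is an analytic diffeomorphism onto $\mathbb S^{d-1}$. If $t=t(x)$ denotes the point of $\partial\sK$ with outer normal $x/\norm x$, then $\xi(x)=t\cdot x$ is analytic.

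Let $x$ be such that $t$ lies in a small compact neighbourhood of $t_0$. All estimates below are uniform on this neighbourhood. After a lattice symmetry we may assume that $\partial_1\hat\sfp(t_0)>0$. Write $x=(x_1,x')$. Since $x$ is a positive multiple of $\nabla\hat\sfp(t)$, we have $x_1\ge c\norm x$. For small $\eps>0$, Fourier inversion at $t-\eps e_1$ gives
\[
e^{\xi(x)}(G-\rho_0)(x)=\int_{[-\pi,\pi]^{d-1}}\frac{d\theta}{(2\pi)^{d-1}}\int_{-\eps-i\pi}^{-\eps+i\pi}\frac{dz}{2\pi i}\;e^{-zx_1-i\theta\cdot x'}\,\frac{\hat\rho_{\rm b}\hat\rho_{\rm f}}{1-\hat\sfp}\bigl(t+(z,i\theta)\bigr).
\]
The support of $\sfp$ generates $\Z^d$. Hence, modulo periods, the only zero of the denominator with $-\eps\le\operatorname{Re}z\le0$ is $(z,\theta)=0$. Near this point the zeros are simple and form a graph $z=g_t(\theta)$, analytic in $(t,\theta)$. By compactness, there are no other zeros with $|\operatorname{Re}z|\le\eps$ when $\eps$ is small.

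Let $\psi$ be a smooth cutoff, equal to $1$ near $\theta=0$ and supported where $|g_t|<\eps/2$. In the part of the integral weighted by $1-\psi$, we can move the $z$-contour slightly to the right of the imaginary axis without meeting a pole. In the part weighted by $\psi$, we move it to $\operatorname{Re}z=\eps$ and collect one residue. The horizontal sides cancel by periodicity. We obtain
\[
e^{\xi(x)}G(x)=\int\psi(\theta)A_t(\theta)e^{-x_1f_t(\theta)}\frac{d\theta}{(2\pi)^{d-1}}+O(e^{-c\norm x}).
\]
Here $f_t(\theta)=g_t(\theta)+i\theta\cdot x'/x_1$, and $A_t(\theta)$ is the value of $\hat\rho_{\rm b}\hat\rho_{\rm f}/\partial_1\hat\sfp$ at the pole. Both are analytic in $(t,\theta)$, and $A_t(0)>0$.

Expanding the equation $\hat\sfp(t+(g_t(\theta),i\theta))=1$ gives
\[
f_t(\theta)=\frac{v\cdot\operatorname{Hess}\hat\sfp(t)\,v}{2\,\partial_1\hat\sfp(t)}+O(\norm\theta^3),\qquad v=(-\theta\cdot x'/x_1,\theta).
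\]
The quadratic part is real and positive definite, so we can choose $\psi$ with $\operatorname{Re}f_t\ge c\norm\theta^2$ on its support. Rescale $\theta$ by $x_1^{-1/2}$ and apply Taylor's formula. The odd terms integrate to zero, and we get an expansion in the powers $x_1^{-(d-1)/2-j}$, $j\ge0$. Its coefficients are Gaussian moments that depend analytically on $t$, and the first is positive.

This proves the expansion near each direction. Finitely many such neighbourhoods cover $\mathbb S^{d-1}$. On their overlaps the coefficients agree in rational directions, by uniqueness of asymptotic expansions, and hence everywhere.
\end{proof}

\end{document}
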